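\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title{Sharp Remainder Estimates for the First Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a convex potential on a convex domain of diameter $d$ in $\R^n$, the first
Dirichlet gap is shown to exceed $3\pi^2/d^2$ by at least $c\,\omega^2/d^4$.
Here $c$ is an absolute constant and $\omega$ is the root mean square distance
of the ground state from the nearest line. For the Laplacian this lowers the
exponent of the width in the estimate of Amato, Bucur and Fragal\`a from $6$ to
the optimal value $2$. We find the best constant for thin domains in every
dimension, and we improve the known bound for the Laplacian on convex domains
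in $S^n$.
\end{abstract}

\section{Introduction}

This paper determines the order of the remainder in the lower bound for the
first gap. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open convex set with
diameter $d$, inradius $r$ and minimal width $w$, and let $V:\Omega\to\R$ be
convex. Denote by $\lambda_1<\lambda_2$ the two lowest eigenvalues of
\[
-\Delta f+Vf=\lambda_i f\quad\text{in }\Omega,\qquad f=0\quad\text{on }\partial\Omega .
\]
From now on $f$ is the positive first eigenfunction with $\int f^2=1$, and
$\lambda=\lambda_2-\lambda_1$.

Singer, Wong, Yau and Yau \cite{swyy} proved $\lambda\ge\pi^2/(4d^2)$, and Yu
and Zhong \cite{yz} proved $\lambda\ge\pi^2/d^2$. Ling \cite{ling} obtained
$\lambda\ge\pi^2/d^2+\frac{31}{50}\alpha$, where $\alpha$ is the best lower
bound for the Hessian of $-\ln f$. Andrews and Clutterbuck \cite{ac} then
established the bound $3\pi^2/d^2$ conjectured by van den Berg \cite{vdb}; other
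proofs are in \cite{ni,gll}. For $V=0$, Amato, Bucur and Fragal\`a \cite{abf}
showed that
\[
\lambda\ge \frac{3\pi^2}{d^2}+c_n\frac{w^6}{d^8}.
\]
They left open whether the exponent $6$ is optimal, and they observed that the
inequality fails for general convex $V$. Rectangles show that the exponent
cannot be less than $2$. Chen and Hauer \cite{ch} recently proved, without a
rate, that limits of ground states which attain $3\pi^2/d^2$ are carried by a
segment. For the Laplacian on convex domains in $S^n$, the bound $3\pi^2/d^2$
and a comparison with a one-dimensional model are due to Seto, Wang and Wei
\cite{sww}, He, Wei and Zhang \cite{hwz}, and Dai, Seto and Wei \cite{dsw}. See
\cite{cwy} for potentials and \cite{w00} for bounds involving $\lambda_1$.

To include potentials we measure the width of the ground state. Put
\[
d\mu=f^2dz,\qquad
\omega^2=\min_{\text{lines }l}\int_\Omega \operatorname{dist}(z,l)^2\,d\mu,\qquad
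E=\lambda_1-\inf_\Omega V .
\]

\begin{theorem}\label{t1}
There is an absolute constant $c>0$ such that, for all $n$, $\Omega$ and $V$ as above,
\[
\lambda_2-\lambda_1\ \ge\ \frac{3\pi^2}{d^2}+c\,\frac{\omega^2}{d^4}
\ \ge\ \frac{3\pi^2}{d^2}+\frac{c\,(n-1)^2}{4E\,d^4}.
\]
In particular, if $V=0$,
\[
\lambda_2-\lambda_1\ \ge\ \frac{3\pi^2}{d^2}+\frac{c}{24}\,\frac{r^2}{d^4}
\ \ge\ \frac{3\pi^2}{d^2}+\frac{c}{96(n+1)}\,\frac{w^2}{d^4}.
\]
\end{theorem}

For thin domains we also obtain the best constant. Let $g_\varrho$ be the
positive normalized first Dirichlet eigenfunction of the ball
$\{|p|<\varrho\}$ in $\R^{n-1}$, extended by zero, and let $j^2/\varrho^2$ be its
eigenvalue. By a classical Bessel integral,
\[
\int|p|^2g_\varrho^2\,dp=M_n\varrho^2,\qquad
M_n=\frac13+\frac{(n-1)(n-5)}{6j^2}\ge\frac18 .
\]

\begin{theorem}\label{t2}
For each $\epsilon>0$ there is $\tau>0$, depending only on $\epsilon$, such that if
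$0<\varrho\le\tau d$ and $E\le j^2/\varrho^2$, then
\[
\lambda_2-\lambda_1\ge\frac{3\pi^2}{d^2}+(1-\epsilon)\,12\pi^2M_n\frac{\varrho^2}{d^4}.
\]
The constant $12\pi^2M_n$ is optimal for every $n$. For $V=0$, over all convex domains,
\[
\liminf_{r/d\to0}\frac{d^4}{r^2}\Big(\lambda-\frac{3\pi^2}{d^2}\Big)=12\pi^2M_n,
\]
and in the plane
\[
\liminf_{w/d\to0}\frac{d^4}{w^2}\Big(\lambda-\frac{3\pi^2}{d^2}\Big)=\pi^2-6 .
\]
\end{theorem}

\begin{theorem}\label{t3}
Let $\Omega\subset S^n$, $n\ge2$, be open and convex with diameter $d<\pi$, and let $V=0$.
Let $\nu_1(\beta)<\nu_2(\beta)$ be the two lowest Dirichlet eigenvalues of
$-\partial_t^2+\beta\sec^2t$ on $(-d/2,d/2)$, and define $\beta$ by
$\nu_1(\beta)=\lambda_1+(n-1)^2/4$. Then $\beta\ge(n^2-1)/4$ and
\[
\lambda_2-\lambda_1\ge\nu_2(\beta)-\nu_1(\beta).
\]
\end{theorem}

\noindent\textit{Remark 1.} It is shown in \cite{ling} that $\lambda\ge2\alpha$.
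Averaging this with Theorem \ref{t1} gives
$\lambda\ge\pi^2/d^2+\frac43\alpha+\frac c3\omega^2/d^4$, which contains the
Euclidean estimate of that paper.

\smallskip\noindent\textit{Remark 2.} The function $\nu_2-\nu_1$ is strictly
increasing. Indeed its derivative is $\int(\psi_2^2-\psi_1^2)\sec^2t\,dt$, with
$\psi_i$ the normalized eigenfunctions, and $|\psi_2|/\psi_1$ increases with
$|t|$. The value $\beta=0$ gives $3\pi^2/d^2$, and $\beta=(n-1)(n-3)/4$ gives the
model of \cite{sww}. So Theorem \ref{t3} strictly improves both bounds. For
$\beta=(n^2-1)/4$ and $d\to\pi$ it gives $n+2$, the gap of the hemisphere.

\smallskip\noindent\textit{Remark 3.} We do not compute $c$. We have not proved
Theorem \ref{t2} with $\epsilon=0$ and no restriction on $\varrho/d$, although
we expect it to hold. On the sphere we treat only $V=0$.

\smallskip
The proofs apply the maximum principle to a function of four collinear points.
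The outer two lie in opposite nodal domains of a second eigenfunction, and the
inner two carry the ground state. Moving the ends of a segment by reflection
comes from \cite{ac}, and comparing values along a segment goes back to Korevaar
\cite{kor}. Nodal intervals are used for the one-dimensional problem in
\cite{ch}. We have not found the four-point function itself in the literature.
As in \cite{abf}, the remainder arises because parallel chords cannot all be
diameters. Our test function averages their loss of length along the ground
state diffusion. Section \ref{s2} states the lemmas and proves the theorems.
The lemmas are proved in Section \ref{s3}.

\section{Proof of the Main Results}\label{s2}

Except in the proof of Theorem \ref{t3}, we work in $\R^n$ and scale so that
$d=\pi$. Put $R=\pi/2$, $k=n-1$ and $\phi=-\ln f$. The function $\phi$ is convex
by Brascamp and Lieb \cite{bl}. It is $C^2$ because $V$ is locally Lipschitz. The
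operator $L=\Delta-2\nabla\phi\cdot\nabla$ generates the semigroup
$P_tg=e^{\lambda_1t}f^{-1}e^{t(\Delta-V)}(fg)$. Its diffusion $Z_t$ is reversible
for $\mu$, and never leaves $\Omega$ since $P_t1=1$.

Let $\Omega'\Subset\Omega$ be a smooth domain, and let $f_2$ be a second Dirichlet
eigenfunction of $-\Delta+V$ on $\Omega'$, with eigenvalue $\lambda_2'$. Extended
by zero, $f_2$ is Lipschitz. The number $\lambda'=\lambda_2'-\lambda_1$ tends to
$\lambda$ as $\Omega'$ exhausts $\Omega$.

A \emph{configuration} is a quadruple $(m,e,s,\sigma)$ with
\[
|e|=1,\qquad |\sigma|\le s,\qquad f_2(m+se)>0>f_2(m-se).
\]
We write $z=m+\sigma e$ and $x=R-s$. For fixed $\Omega'$, $x$ is bounded away from
zero. Set
\[
A=\tfrac12\ln|f_2(m+se)f_2(m-se)|,\qquad
B=\tfrac12[\phi(m+\sigma e)+\phi(m-\sigma e)].
\]
For a test function $F=F(s,\sigma,z,e)$, define
\[
\Theta=A+B-\ln\sin2s+\ln\cos\sigma+F .
\]
If $F-\eta\ln\sin 2s$ is bounded and continuous for some $\eta>0$, then $\Theta$
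attains its maximum. Indeed $A\le\ln s+\text{const}$, so $\Theta\to-\infty$ as
$s\to0$. For $s$ bounded below, $\Theta\to-\infty$ as $f_2(m\pm se)\to0$.

In derivatives of $F$ the four arguments are independent, and $\nabla$ and $L$ act
on $z$. We denote by $|D_eF|$ the upper limit of
$|F(s,\sigma,z',e')-F(s,\sigma,z',e)|/|e'-e|$ as $(z',e')\to(z,e)$. Finally,
\[
\LL=\partial_s^2+4\cot2s\,\partial_s+\partial_\sigma^2-2\tan\sigma\,\partial_\sigma .
\]

\begin{lemma}\label{l1}
Suppose that $\Theta$ has a local maximum at a configuration near which $F$ is
$C^2$ in $(s,\sigma,z)$.

\textup{(a)} If $|\sigma|<s$, then at that configuration
\[
\lambda'-3\ge\LL F+LF+2e\cdot\nabla F_\sigma-F_s^2-2|\nabla F|^2-\frac{|D_eF|^2}{s^2-\sigma^2}.
\]

\textup{(b)} If $\sigma=s$, $F$ depends only on $(s,\sigma)$, and
$F_s+F_\sigma\le\cot s$ there, then
\[
\lambda'-3\ge\LL F+2F_{s\sigma}-F_s^2 .
\]
\end{lemma}

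When $F=F(s,\sigma)$ is even in $\sigma$, so is $\Theta$, and (b) also covers
$\sigma=-s$. Note that
\begin{equation}\label{corr}
\LL\ln\sin2s=4\csc^22s-8,\qquad 4\csc^22s\ge x^{-2}.
\end{equation}
Taking $F=\eta\ln\sin2s$ and letting $\eta\to0$ already gives $\lambda\ge3$, the
theorem of \cite{ac}.

Now let $0<\theta\le1/12$ and $0<a<1$, and put $x_0=a/\theta$ and
$\Lambda=\sqrt a/\theta^2$. Below, $C$ denotes an absolute constant and $C_\theta$ a
constant depending only on $\theta$. Let $\ell(z,e)$ be the length of the chord
of $\Omega$ through $z$ in the direction $e$, and define
\[
\chi_e(z)=\min\Big\{x_0,\ \inf_{z',e'}\big[R-\tfrac12\ell(z',e')+\Lambda(|z-z'|+|e-e'|)\big]\Big\}.
\]
Then $0\le\chi_e\le x_0$, and $\chi$ is $\Lambda$-Lipschitz in $z$ and in $e$. Every
configuration satisfies $x>\chi_e(z)$.

\begin{lemma}\label{l2}
For $0<y\le x_0$, the projection of $\{\chi_e<y\}$ on $e^\perp$ has diameter at
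most $(1+\theta)\sqrt{8Ry}$.
\end{lemma}

\begin{lemma}\label{l3}
For $t>0$ there is $K_t$, depending only on $t$, such that for every starting point
the law of $Z_t$ is $h\,d\mu$ with $K_t^{-1}\le h\le K_t$ and $|\nabla h|\le K_t$.
\end{lemma}

\begin{lemma}\label{l4}
On $\{z\in\Omega,\ \chi_e(z)<x<R\}$ there is a continuous function $U(x,z,e)$, of
class $C^2$ in $(x,z)$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $U_{xx}+\frac2xU_x+LU=0$ and $0\le U\le\min(1,x_0/x)$.
\item[\rm(ii)] $|\nabla U|$ and $|D_eU|$ are at most $\Lambda(1/x+|U_x|)$.
\item[\rm(iii)] $|\nabla U|+x|U_x|\le C_\theta\,(a/x^2+\sqrt a\,|U_x|)$.
\item[\rm(iv)] If $x\ge2x_0$ and $P_t\chi_e\ge a$ on $\Omega$, then
$xU\ge a\,(1-8t/x^2-C_\theta K_ta^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l5}
Let $\zeta(\sigma)=(1+\theta\ln\cos\sigma)_+^3$ and $G=-2s\cot2s-\sigma\tan\sigma$.
There is an absolute constant $C_0$ such that, for $|\sigma|\le s<R$,
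\[
\LL(\zeta G)\ge6-C_0\theta/x^2 ,
\]
and, when $\sigma=s$,
\[
\LL(\zeta G)+2(\zeta G)_{s\sigma}\ge6-C_0\theta/x^2,\qquad
|(\partial_s+\partial_\sigma)(\zeta G)|\le C_0 .
\]
\end{lemma}

\begin{lemma}\label{l6}
Let $\psi\in H^1_0(\Omega)$ be bounded and nonnegative, with $\int\psi^2=1$ and
$-\Delta\psi\le j^2\varrho^{-2}\psi$. Let $S\subset e^\perp$ be measurable, and let
$S^*\subset\R^k$ be a ball centered at $0$ with $|S^*|\ge|S|$. Then
$\int_{S+\R e}\psi^2\le\int_{S^*}g_\varrho^2$.
\end{lemma}

Theorems \ref{t1} and \ref{t2} both follow from the next estimate.

\begin{theorem}\label{t4}
There are $t_0,a_0>0$, depending only on $\theta$, with the following property. If
$a<a_0$ and $P_{t_0}\chi_e(z)\ge a$ for all $z$ and $e$, then
\[
\lambda\ge3+(1-C\theta)\,\frac{6a}{R}.
\]
\end{theorem}

\begin{proof}
We choose $\kappa\ge1$ large, then $\delta\le\frac12e^{-1/\theta}$ small, then $a_0$
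small, each depending only on $\theta$. The constants $C_\theta$ do not depend on
these choices. Put
\[
b=(1-8\theta)a/R,\qquad \eta=2C_0\theta b,\qquad
\delta'=\theta^2\delta,\qquad t_0=\theta\delta'^2/8 .
\]
The function $H(U)=-(1-\theta)\ln(1-(1-\theta)U)$ satisfies, on $[0,1]$,
\[
\tfrac12\le(1-\theta)^2\le H'\le1/\theta,\qquad H''\ge(1+\theta)H'^2 .
\]
Define
\[
N(x,z,e)=H(U)+\kappa a\ln x-\frac{2a}{\theta\delta}.
\]
At $x=\delta$ we have $H(U)\le2U\le2a/(\theta\delta)$, so $N<0$. At $x=\delta'$,
Lemma \ref{l4}(iv) gives $U\ge(1-2\theta)a/\delta'$ if $a_0$ is small. If $\delta$ is
so small that $\kappa\delta'|\ln\delta'|\le\theta$, it follows that
$N\ge(1-7\theta)a/\delta'>bR/\delta'$ there. Hence
\[
Q=\begin{cases}N-bR/x,&x\le\delta',\\
\max(N-bR/x,\,0),&\delta'\le x\le\delta,\\
0,&x\ge\delta\end{cases}
\]
is continuous. We use the test function
\[
F=\eta\ln\sin2s+\zeta(\sigma)\,(bG+Q)
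\]
and consider a configuration at which $\Theta$ is maximal. There are two cases.

\smallskip
\emph{Case (I): either $x>\delta'$ and $Q=0$, or $\cos\sigma<e^{-1/\theta}$.}
Then $\zeta Q\ge0$ near the configuration, with equality at it. So $\Theta$ still
has a local maximum if we replace $F$ by $\eta\ln\sin2s+b\zeta G$. When
$\sigma=s$, Lemma \ref{l5} gives
\[
F_s+F_\sigma\le\eta\cot s+C_0b\,\mathbf 1_{\{\zeta>0\}}\le\cot s
\]
for small $a_0$, because $\cot s\ge e^{-1/\theta}$ where $\zeta>0$. Also
$|G_s|\le C/x^2$, so $F_s^2\le8\eta^2\csc^22s+Cb^2\delta'^{-4}$. Whichever part of
Lemma \ref{l1} applies, Lemma \ref{l5} and \eqref{corr} give
\[
\lambda'-3\ge6b-\frac{C_0\theta b}{x^2}+\eta(4-8\eta)\csc^22s-8\eta-Cb^2\delta'^{-4}
\ge(6-C\theta)b
\]
if $a_0$ is small.

\smallskip
\emph{Case (II): otherwise.} Now $x<\delta$, $\cos\sigma\ge e^{-1/\theta}$, and
$Q\ge N-bR/x$ near the configuration, with equality at it. So we may replace $F$ by
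\[
\eta\ln\sin2s+b\zeta G_1+\zeta N,\qquad G_1=G-R/x .
\]
In this region $s-|\sigma|\ge\frac12e^{-1/\theta}$, so Lemma \ref{l1}(a) applies. The
functions $\zeta$ and $G_1$ and their derivatives up to order two are bounded by
$C_\theta$. Moreover $|\zeta'|\le C_\theta\sqrt\zeta$ and $|N|\le C_\theta\kappa a/x$.

The part of $\LL$ acting on $s$ is $\partial_x^2+(2/x+O(x))\partial_x$. By
\eqref{corr} and Lemma \ref{l4}(i),
\[
\LL F+LF+2e\cdot\nabla F_\sigma\ge\frac{\eta}{x^2}-C_\theta\frac{\kappa a}{x}
+\zeta\Big(H''U_x^2+\frac{\kappa a}{x^2}\Big)
-C_\theta\sqrt\zeta\,\big(|\nabla U|+x|U_x|\big).
\]
Since $\eta$ is comparable to $\theta a$, Lemma \ref{l4}(iii) and Young's inequality
give
\[
C_\theta\sqrt\zeta\,\big(|\nabla U|+x|U_x|\big)\le
\frac{\eta}{4x^2}+C_\theta\zeta\frac a{x^2}+\frac\theta{16}\zeta U_x^2+C_\theta a .
\]
Next, $F_s=-\zeta H'U_x+O(C_\theta\kappa a/x)$. Therefore
\[
\zeta H''U_x^2-F_s^2\ge\zeta\big[H''-(1+\tfrac\theta2)H'^2\big]U_x^2
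-C_\theta\frac{\kappa^2a^2}{x^2}
\ge\frac\theta8\zeta U_x^2-C_\theta\frac{\kappa^2a^2}{x^2}.
\]
Finally, Lemma \ref{l4}(ii) gives
\[
2|\nabla F|^2+\frac{|D_eF|^2}{s^2-\sigma^2}\le C_\theta\zeta a\,(x^{-2}+U_x^2).
\]
Putting these into Lemma \ref{l1}(a), we get
\[
\lambda'-3\ge\frac{\frac34\eta-C_\theta\kappa a\delta-C_\theta\kappa^2a^2}{x^2}
+(\kappa-C_\theta)\zeta\frac a{x^2}+\Big(\frac\theta{16}-C_\theta a\Big)\zeta U_x^2 .
\]
Choose $\kappa\ge C_\theta$, and then $\delta$ and $a_0$ small. The right side is then
at least $\eta/(2\delta^2)\ge6b$.

\smallskip
In both cases $\lambda'-3\ge(6-C\theta)b$. Let $\Omega'$ exhaust $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix an absolute $\theta$ for which $(1-C\theta)6/R\ge1$ in Theorem \ref{t4}. Then
$t_0$, $a_0$ and $K=K_{t_0}$ are absolute. If $\lambda-3\ge a_0$, the first
inequality follows from $\omega\le\pi$.

Otherwise take any $a$ with $0\le\lambda-3<a<a_0$. By Theorem \ref{t4} there are a
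direction $e$ and a density $h$ as in Lemma \ref{l3} with
$\int\chi_eh\,d\mu<a$. The set $\{\chi_e<2a\}$ has $h\,d\mu$-measure at least $1/2$,
hence $\mu$-measure at least $1/(2K)$. By Lemma \ref{l2} it lies within distance
$C\sqrt a$ of a line $l$ parallel to $e$.

The projection of $\mu$ on $e^\perp$ is log-concave. Lov\'asz and Simonovits
\cite{ls} proved that if a log-concave probability measure gives mass $q$ to a
ball, then the complement of the concentric ball $t$ times as large has mass at
most $(1-q)^{(t+1)/2}$, for $t\ge1$. Integrating this tail bound gives
$\omega^2\le CK^2a$. Letting $a$ decrease to $\lambda-3$ proves the first inequality.

Let $p$ be the displacement of $z$ from an optimal line. Then
\[
k=-\int p\cdot\nabla(f^2)\le2\omega\|\nabla f\|_2\le2\omega\sqrt E,
\]
which is the second inequality. If $V=0$, the test function $r^2-|z|^2$ on an
inscribed ball gives $E\le n(n+4)/(2r^2)$, so $k^2/(4E)\ge r^2/24$. The last
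inequality follows from Steinhagen's bound $w\le2\sqrt{n+1}\,r$ \cite{st}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
\emph{The lower bound.} Take $\theta$ small in terms of $\epsilon$, and put
\[
a_*=\frac{M_n\varrho^2}{2R},\qquad a=(1-4\theta)a_*,\qquad
K=K_{t_0},\qquad J=\frac{K^3}{\theta a}.
\]
For small $\tau$ we have $a<a_0$. Fix $z$ and $e$, and let $h\,d\mu$ be the law of
$Z_{t_0}$ started at $z$. Let $\psi$ be the positive normalized ground state of
$-\Delta+V+J\chi_e$, with eigenvalue $\tilde\lambda$. Testing with $\sqrt h\,f$ gives
\[
\lambda_1+J\int\chi_e\psi^2\le\tilde\lambda
\le\lambda_1+\int|\nabla\sqrt h|^2d\mu+J\int\chi_eh\,d\mu .
\]
Since $|\nabla\sqrt h|^2\le K^3$, we obtain
\begin{equation}\label{pen}
P_{t_0}\chi_e(z)\ge\int\chi_e\psi^2-\theta a .
\end{equation}
Also $\tilde\lambda\le\lambda_1+Jx_0=\lambda_1+K^3/\theta^2$, and $j\ge\pi/2$. So for
small $\tau$ we have $-\Delta\psi\le j^2\varrho'^{-2}\psi$ with
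$\varrho'^2=\varrho^2/(1+\theta)$.

By Lemma \ref{l2} and the isodiametric inequality, the projection of
$\{\chi_e<y\}$ has measure at most that of a ball of radius
$(1+\theta)\sqrt{2Ry}$. Lemma \ref{l6} therefore gives
\[
\int_{\{\chi_e\ge y\}}\psi^2\ge\int_{\{|p|^2\ge2R(1+\theta)^2y\}}g_{\varrho'}^2,
\qquad 0<y\le x_0 .
\]
Because $M_n\ge1/8$ and $\theta\le1/12$, we have $x_0\ge\varrho^2/(2R)$. Integration
in $y$ yields $\int\chi_e\psi^2\ge a_*/(1+\theta)^3\ge(1-3\theta)a_*$. By \eqref{pen},
the hypothesis of Theorem \ref{t4} holds. Hence
\[
\lambda\ge3+(1-C\theta)\,12M_n\varrho^2/\pi^2,
\]
which is the claim for $d=\pi$.

\emph{Inradius and width.} Let $V=0$. Some point of $\overline\Omega$ is at distance
at least $d/2$ from the center of an inscribed ball. By convexity, $\Omega$ contains
a circular cylinder of radius $(1-\epsilon)r$ and length $\epsilon d/2$. Thus
$\varrho=(1-2\epsilon)r$ is admissible when $r/d$ is small.

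In the plane, the longest chord orthogonal to a diameter has length at least $w$
and meets that diameter. With the farther end of the diameter it spans a triangle
containing a rectangle with sides $(1-\epsilon)w$ and $\epsilon d/2$. So
$\varrho=(1-2\epsilon)w/2$ is admissible when $w/d$ is small. Since $j=\pi/2$ for
$n=2$, we have $3\pi^2M_2=\pi^2-6$.

\emph{Optimality.} Take $V=0$ and
\[
\Omega=\{(t,p)\in\R\times\R^k:\ |p|<r,\ |t|<R(p)\},\qquad R(p)=\sqrt{R^2-|p|^2}.
\]
This domain has $d=\pi$, inradius $r$, width $2r$, and $\lambda_1=j^2/r^2+O(1)$ as
$r\to0$. Put
\[
\bar R=\int R(p)g_r^2\,dp=R-\frac{M_nr^2}{2R}+O(r^4).
\]
By the Poincar\'e inequality on the lines $p=\text{const}$, $\lambda_1$ is at least
the first Dirichlet eigenvalue of $-\Delta_p+R^2/R(p)^2$ on $\{|p|<r\}$. This
potential has oscillation $O(r^2)$, while the gap of the ball has order $r^{-2}$.
First order perturbation theory gives
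\[
\lambda_1\ge j^2/r^2+R^2/\bar R^2-O(r^4).
\]

Let $\xi=\pi/\bar R$ and $D(p)=R(p)-\bar R=O(r^2)$. Let $q(t,p)$ be odd in $t$, equal
to $\sin\xi t$ for $0\le t\le\bar R-r$, and equal to
\[
\frac{\sin\xi r}{\sin\xi(r+D)}\,\sin\xi(R(p)-t)
\qquad\text{for }\bar R-r\le t\le R(p).
\]
Then $\int|\nabla_pq|^2dt=O(r^3)$, and
\[
\int_0^{R(p)}(q_t^2-\xi^2q^2)\,dt
=\xi\sin^2(\xi r)\,[\cot\xi(r+D)-\cot\xi r]=-\xi^2D+O(r^3).
\]
Since $\int Dg_r^2=0$, the Rayleigh quotient of $g_rq$ is $j^2/r^2+\xi^2+O(r^3)$.
This function is odd in $t$, so it is orthogonal to $f$. Consequently
\[
\lambda\le3R^2/\bar R^2+O(r^3)=3+12M_nr^2/\pi^2+O(r^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Now $R=d/2$ and $k=n-1$. Write points of $S^n$ as $(y\cos t,\sin t)$ with
$y\in S^k$. Place two points of $\overline\Omega$ at distance $d$ on one meridian, at
$t=\pm R$. The triangle inequality with the poles shows that $|t|<R$ on $\Omega$.
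The open convex cone over $\Omega$ misses the polar axis, so we may also assume
$y_1>0$ on $\Omega$. Separating variables, with the factor $y_1\cos^{-k/2}t$, shows
that $\{|t|<R,\ y_1>0\}$ has first eigenvalue $\nu_1((n^2-1)/4)-k^2/4$. Since
$\nu_1$ increases from $-\infty$ to $\infty$, $\beta$ is well defined and
$\beta\ge(n^2-1)/4$.

Write $\nu_i=\nu_i(\beta)$, and let $\psi_1>0$ be the first eigenfunction of the
model. For $\nu_1<\nu<\nu_2$ let $\psi$ solve
\[
\psi''=(\beta\sec^2t-\nu)\psi,\qquad\psi(R)=0,\qquad\psi'(R)=-1 .
\]
As $\nu_2$ is the first Dirichlet eigenvalue on $(0,R)$, we have $\psi>0$ on $[0,R)$.
The Wronskian $\psi'\psi_1-\psi\psi_1'$ decreases there and vanishes at $R$. So
$\psi'/\psi\ge\psi_1'/\psi_1$ on $[0,R)$.

Take $\Omega'$, $f_2$ and $\phi$ as before. Let $(m,e)$ be an orthonormal pair in
$\R^{n+1}$. Define configurations, with $s<R$, and the functions $A$ and $B$ as
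before, using $\gamma(t)=m\cos t+e\sin t$ in place of $m+te$. The function
\[
\Theta=A+B-\ln\big(\psi(s)\cos^{-k/2}s\big)+\ln\big(\psi_1(\sigma)\cos^{-k/2}\sigma\big)
\]
attains its maximum, since $\psi(0)>0$. By evenness we may assume $\sigma\ge0$ at the
maximum. There $\iota:=\Theta_\sigma=-\Theta_s$ is nonnegative, and it vanishes
unless $\sigma=s$. Thus
\begin{equation}\label{sph1}
A_s-\tfrac k2\tan s=\psi'/\psi-\iota,\qquad
B_\sigma+\tfrac k2\tan\sigma=-\psi_1'/\psi_1+\iota .
\end{equation}

Complete $(m,e)$ to an orthonormal basis by $v_1,\dots,v_k$. Split the gradient of
$\ln|f_2|$ at $\gamma(\pm s)$ into parts even and odd in $s$, tangent and normal to
$\gamma$. The mean of the two squared norms is $A_s^2+I_A$, where $I_A$ is the sum
of the squares of the even tangent, even normal and odd normal parts. Define $I_B$
likewise from $\phi$ at $\gamma(\pm\sigma)$.

We use the first order conditions for three motions: sliding along $\gamma$,
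rotating $m$ toward $v_i$, and rotating $e$ toward $v_i$. They show that the three
parts for $A$ are those for $B$ multiplied by $-1$, $-\cos\sigma/\cos s$ and
$-\sin\sigma/\sin s$, respectively. Hence $I_A\cos^2s\le I_B\cos^2\sigma$.

Let $\mathcal T$ be the sum over $i$ of the second derivatives along the rotations
of $m$ toward $v_i$. For any $C^2$ function $g$ on the sphere,
\[
\mathcal T[g(\gamma(t))]=\cos^2t\,(\Delta g-g_{tt}+k\tan t\,g_t),
\]
where $g_t$ and $g_{tt}$ are derivatives along $\gamma$. Using the eigenvalue
equations and \eqref{sph1}, and writing $\beta_0=\beta+\frac k2-\frac{k^2}4$, we find
\begin{align*}
\cos^2s\,\Theta_{ss}+\mathcal TA&=\cos^2s\,\Big[\nu-\lambda_2'-\tfrac{k^2}4
 +2\iota\tfrac{\psi'}{\psi}-\iota^2-I_A\Big]-\beta_0,\\
\cos^2\sigma\,\Theta_{\sigma\sigma}+\mathcal TB&=\cos^2\sigma\,\Big[\lambda_1+\tfrac{k^2}4-\nu_1
 -2\iota\tfrac{\psi_1'}{\psi_1}+\iota^2+I_B\Big]+\beta_0 .
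\end{align*}
The sum of the left sides is nonpositive. When $\sigma=s$, this follows by using the
direction $\partial_s+\partial_\sigma$ and the fact that $\Theta_{s\sigma}=0$. On the
right, $\lambda_1+k^2/4=\nu_1$, and the terms containing $\iota$, $I_A$ and $I_B$ have
a nonnegative sum. Therefore $\lambda_2'+k^2/4\ge\nu$. Let $\nu\to\nu_2$ and let
$\Omega'$ exhaust $\Omega$.
\end{proof}

\section{Estimates and Lemmas}\label{s3}

\begin{proof}[Proof of Lemma \ref{l1}]
Define $v_A,v_B\perp e$ by
\begin{align*}
\nabla\ln|f_2|(m\pm se)&=\nabla_mA\pm(A_se+v_A),\\
\nabla\phi(m\pm\sigma e)&=\nabla_mB\pm(B_\sigma e+v_B).
\end{align*}
The eigenvalue equations read
\[
\Delta\ln|f_2|=V-\lambda_2'-\big|\nabla\ln|f_2|\big|^2,\qquad
\Delta\phi=\lambda_1-V+|\nabla\phi|^2 .
\]
Let $\Delta^\perp$ be the Laplacian in $m$ along $e^\perp$. The function
$V(m+te)+V(m-te)$ is even and convex in $t$, and $|\sigma|\le s$. Hence
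\begin{multline}\label{four}
A_{ss}+B_{\sigma\sigma}+\Delta^\perp(A+B)\\
\ge-\lambda'+(B_\sigma^2-A_s^2)+(|\nabla_mB|^2-|\nabla_mA|^2)+(|v_B|^2-|v_A|^2).
\end{multline}

(a) Write $q=\nabla F=q_1e+q^\perp$ with $q^\perp\perp e$. The first order conditions
in $s$, $\sigma$, $m$ and $e$ are
\begin{gather*}
A_s=2\cot2s-F_s,\qquad B_\sigma+q_1=\tan\sigma-F_\sigma,\\
\nabla_mA=-\nabla_mB-q,\qquad |sv_A+\sigma(v_B+q^\perp)|\le|D_eF| .
\end{gather*}
By the last of these and the Cauchy--Schwarz inequality,
\[
|v_A|^2\le|v_B+q^\perp|^2+\frac{|D_eF|^2}{s^2-\sigma^2}.
\]
Since $\nabla\phi(z)=\nabla_mB+B_\sigma e+v_B$, the right side of \eqref{four} is at
least
\[
-\lambda'+(\tan\sigma-F_\sigma)^2-(2\cot2s-F_s)^2
-2\nabla\phi(z)\cdot q-2|q|^2-\frac{|D_eF|^2}{s^2-\sigma^2}.
\]
At the maximum, $(\partial_s^2+\partial_\sigma^2+\Delta^\perp)\Theta\le0$, where the
derivatives are taken in the variables $(m,e,s,\sigma)$. This expression is the left
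side of \eqref{four} plus
\[
4\csc^22s-\sec^2\sigma+F_{ss}+F_{\sigma\sigma}+2e\cdot\nabla F_\sigma+\Delta F .
\]
Adding, and discarding the nonnegative term $F_\sigma^2$, gives (a).

(b) Here $\nabla_mA=-\nabla_mB$ and $v_A=-v_B$. With
$\iota=\Theta_\sigma=-\Theta_s\ge0$ we have $A_s=2\cot2s-F_s-\iota$ and
$B_\sigma=\tan s-F_\sigma+\iota$. Since $2\cot2s+\tan s=\cot s$,
\[
B_\sigma^2-A_s^2=(\tan s-F_\sigma)^2-(2\cot2s-F_s)^2+2\iota(\cot s-F_s-F_\sigma).
\]
The last term is nonnegative. Now combine \eqref{four} with
$((\partial_s+\partial_\sigma)^2+\Delta^\perp)\Theta\le0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
Let $\chi_e(z_i)<y$ for $i=1,2$. There are chords with midpoints $m_i$, directions
$e_i$ and half-lengths $s_i>R-y$, passing through points $z_i'$ with
$|z_i-z_i'|+|e-e_i|<y/\Lambda$. Each chord's front end is within distance $2R$ of
the other chord's back end. By the parallelogram law,
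\[
|m_1-m_2|^2+|s_1e_1+s_2e_2|^2\le4R^2 .
\]
On the other hand,
\[
|s_1e_1+s_2e_2|^2=(s_1+s_2)^2-s_1s_2|e_1-e_2|^2\ge4R^2-8Ry-4R^2y^2/\Lambda^2 .
\]
Thus $|m_1-m_2|\le\sqrt{8Ry}+2Ry/\Lambda$. The projection of $z_i-m_i$ on $e^\perp$
has length at most $Ry/\Lambda$. The required diameter is therefore at most
$\sqrt{8Ry}\,(1+\sqrt{2Ry}/\Lambda)$, and
$\sqrt{2Ry}/\Lambda\le\sqrt\pi\,\theta^{3/2}\le\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l3}]
We use Wang's Harnack inequality \cite{w97}, and recall its proof by coupling from
\cite{atw}. Since $\phi$ is convex, the distance between two copies of $Z$ driven by
the same Brownian motion does not increase. Start them at $z$ and $z'$, and give the
second an extra drift of size $|z-z'|/t$ toward the first. They then meet by time
$t$. Girsanov's theorem gives $P_tg(z')=\EE_z[\mathcal R\,g(Z_t)]$ with
$\EE\mathcal R=1$ and $\EE\mathcal R^2\le e^{|z-z'|^2/2t}$. Hence, for bounded $g$,
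\begin{equation}\label{harn}
(P_tg(z'))^2\le e^{\pi^2/2t}P_t(g^2)(z),\qquad
|\nabla P_tg|\le\frac{\|g\|_\infty}{\sqrt{2t}} .
\end{equation}
Integrating the first inequality in $z$ gives
$\|P_t\|_{L^2(\mu)\to L^\infty}\le e^{\pi^2/4t}$. By symmetry, the density $g$ of
$Z_{2t}$ is at most $e^{\pi^2/2t}$.

The density of $Z_{3t}$ is $h=P_tg$, so \eqref{harn} bounds $h$ and $|\nabla h|$
from above. Finally $\sup h\ge1$, so
$1\le e^{\pi^2/2t}P_t(g^2)\le e^{\pi^2/t}h$ everywhere.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l4}]
Let $X_t$ be a real Brownian motion with generator $\partial_x^2$, started at $x$ and
independent of $Z$, with $Z_0=z$. Put
\[
T=\inf\{t\ge0:X_t\le\chi_e(Z_t)\},\qquad u(x,z,e)=\EE X_T,\qquad U=u/x .
\]
On $\{x>\chi_e(z)\}$ we have $X_T=\chi_e(Z_T)$. There $u$ is $C^2$ in $(x,z)$ and
$u_{xx}+Lu=0$, by the strong Markov property and interior regularity. Also
$0\le u\le\min(x,x_0)$. This proves (i).

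By optional stopping,
\[
v:=x-u=\lim_{y\to\infty}y\,\PP(X\text{ reaches }y\text{ before }T).
\]
Let $\epsilon=|z-z'|+|e-e'|$, and drive the diffusions from $z$ and $z'$ by the same
Brownian motion. Then $|\chi_e(Z_t)-\chi_{e'}(Z'_t)|\le\Lambda\epsilon$ for all $t$. It
follows that
\[
v(x-\Lambda\epsilon,z,e)\le v(x,z',e')\le v(x+\Lambda\epsilon,z,e).
\]
So $u$ is jointly continuous, and $|\nabla u|,|D_eu|\le\Lambda v_x$. Since
$v_x=1-U-xU_x\le1+x|U_x|$, this proves (ii). For $x\le2x_0$, (iii) follows from (ii).

For $x\ge2x_0$, stop $X$ when it first reaches $x_0$. With $g=u(x_0,\cdot,e)$ and
$y=x-x_0\ge x/2$,
\begin{equation}\label{poisson}
u(x,\cdot,e)=\int_0^\infty P_tg\ \frac{y}{\sqrt{4\pi t^3}}\,e^{-y^2/4t}\,dt .
\end{equation}
As $0\le g\le x_0$, differentiation and \eqref{harn} give
$|u_x|+|\nabla u|\le Cx_0/x$. This completes (iii).

For (iv), we first compare $g$ with $\chi_e$. Start $X$ at $x_0$ and $Z$ with law
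$\mu$. The time $T$ is at most the time at which $X$ reaches $0$, so
$\PP(T>t_1)\le x_0/\sqrt{t_1}$ for any $t_1>0$. By the Lyons--Zheng decomposition
\cite[\S5.7]{fot}, on $[0,t_1]$ the process $\chi_e(Z_t)-\chi_e(Z_0)$ is half the
difference of increments of a forward and a backward martingale. Both have quadratic
variation at most $2\Lambda^2t_1$. Doob's inequality gives
\[
\|g-\chi_e\|_{L^1(\mu)}\le\EE|\chi_e(Z_T)-\chi_e(Z_0)|
\le x_0^2/\sqrt{t_1}+C\Lambda\sqrt{t_1}.
\]
With $t_1=a^{3/2}$ this is at most $C_\theta a^{5/4}$.

By Lemma \ref{l3} and the hypothesis, $P_tg\ge a-C_\theta K_ta^{5/4}$ on $\Omega$.
The same bound holds at all later times. The probability measure in \eqref{poisson}
gives $[0,t]$ mass at most $2t/y^2\le8t/x^2$, by Doob's inequality. Since $g\ge0$,
(iv) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l5}]
Direct computation gives $\LL(-2s\cot2s)=8$ and $\LL(-\sigma\tan\sigma)=-2$, so
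$\LL G=6$. The function $G$ decreases in $|\sigma|$ and $G(s,s)=-s\cot s$. Hence
$-1\le G\le C/x$. Also $|\tan\sigma|\le1/x$.

Write $\zeta=Y(\ln\cos\sigma)$, where $Y(y)=(1+\theta y)_+^3$. For $y\le0$ we have
$0\le Y'\le3\theta$ and $0\le Y''\le6\theta^2$. Then
\begin{gather*}
\zeta'=-Y'\tan\sigma,\qquad \LL\zeta=(Y'+Y'')\tan^2\sigma-Y',\\
1-\zeta\le3\theta\ln\sec\sigma\le C\theta/x^2 .
\end{gather*}
Therefore $6\zeta+G\LL\zeta\ge6-C\theta/x^2$. Now
\[
\LL(\zeta G)=6\zeta+G\LL\zeta+2\zeta'G_\sigma,
\]
and $\zeta'G_\sigma\ge0$. This is the first claim.

On $\sigma=s$, adding $2(\zeta G)_{s\sigma}=2\zeta'G_s$ turns the last term into
$-2\zeta'(s\cot s)'$, whose modulus is at most $C\theta/x$. Finally,
$|(\zeta\,s\cot s)'|\le3\theta s+|(s\cot s)'|\le C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l6}]
This is Chiti's comparison \cite{chiti}, applied to a marginal. For $p\in e^\perp$ put
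$\bar\psi(p)=(\int\psi(p+te)^2dt)^{1/2}$. Then $\bar\psi\in H^1(\R^k)$ is bounded with
compact support, and $|\nabla\bar\psi|^2\le\int|\nabla_p\psi|^2dt$.

Let $\Phi\ge0$ be Lipschitz and vanish near $0$. Testing the inequality for $\psi$
with $\psi\,\Phi(\bar\psi)/\bar\psi$ gives
\[
\int\Phi'(\bar\psi)|\nabla\bar\psi|^2\le j^2\varrho^{-2}\int\bar\psi\,\Phi(\bar\psi).
\]
Let $I(v)$ and $I_0(v)$ be the integrals over $(0,v)$ of the decreasing
rearrangements of $\bar\psi$ and $g_\varrho$. Let $b_k$ be the volume of the unit
ball in $\R^k$. Talenti's argument \cite{tal} uses only the last inequality for
truncations $\Phi$, the coarea formula and the isoperimetric inequality. It gives
\[
I''\ge-q(v)I\quad\text{a.e.},\qquad
q(v)=j^2\varrho^{-2}k^{-2}b_k^{-2/k}v^{2/k-2},
\]
with equality for $I_0$ on $(0,b_k\varrho^k)$.

On that interval $I'I_0-II_0'$ starts from $0$ and is nondecreasing. Hence $I'>0$ and
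\[
I''/I'\ge-qI/I'\ge-qI_0/I_0'=I_0''/I_0' .
\]
So $I'/I_0'$ is nondecreasing there, and $I_0'=0$ beyond. Since $I'^2$ and $I_0'^2$
both have integral $1$, it follows that $\int_0^vI'^2\le\int_0^vI_0'^2$ for all $v$.
Take $v=|S|$ and use $\int_S\bar\psi^2\le\int_0^{|S|}I'^2$.
\end{proof}

\end{document}
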